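\documentclass{article}

\usepackage{indentfirst}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\allowdisplaybreaks
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Li}{\operatorname{Li}_2}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}

\begin{document}

\title{Finite surgeries on hyperbolic knots in $S^3$ are integral}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Boyer and Zhang conjectured that a surgery on a hyperbolic knot in $S^3$ with finite fundamental group must have integral slope. Work of Li--Ni and Ni--Zhang left eight possible exceptions. We rule them out, which proves the conjecture. More generally, the $(-2,3,7)$ pretzel knot is, up to mirror image, the only hyperbolic knot with a cyclic slope and a finite slope at distance two. The proof constructs a function of degree at most two on the character variety, and combines the volume of representations with potential theory.
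\end{abstract}

\section{Introduction}

Let $M$ be a compact orientable $3$--manifold with torus boundary whose interior has a complete hyperbolic metric of finite volume. Write $M(\alpha)$ for the filling along a slope $\alpha$, and $\Delta(\alpha,\beta)$ for the distance between two slopes. We call $\alpha$ {\it finite} or {\it cyclic} if $\pi_1(M(\alpha))$ is. Two cyclic slopes have distance at most one \cite{CGLS}, and Boyer and Zhang \cite{BZ1} showed that a cyclic slope and a finite slope have distance at most two. The meridian of a knot in $S^3$ is cyclic, so a finite slope of a hyperbolic knot has denominator at most two. They expected more.

\begin{conj}[Boyer--Zhang]\label{conj:BZ}
Every nontrivial finite slope of a hyperbolic knot in $S^3$ is an integer.
\end{conj}

Li and Ni \cite{LN} used Heegaard Floer correction terms to show that a counterexample must have one of ten slopes, and the knot Floer homology of a specific torus knot or cable knot. Ni and Zhang \cite{NZ} excluded $17/2$ and $23/2$. This left $p/2$ with
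$$p\in\{43,45,51,53,77,83,103,113\}.$$
The recent results of Schmalian and Sivek \cite{SS} concern finite slopes greater than $4g(K)-3$, a range which contains none of these. We exclude all eight.

\begin{thm}\label{thm:Main}
Conjecture~\ref{conj:BZ} is true.
\end{thm}

Hence the non-integral finite surgeries on nontrivial knots in $S^3$ are exactly those on torus knots and their cables found in \cite{Moser,BH}; see \cite{BZ1}. Theorem~\ref{thm:Main} is a special case of the next result, in which the meridian counts as a cyclic slope.

\begin{thm}\label{thm:Dist2}
Suppose that a hyperbolic knot $K\subset S^3$ has a cyclic slope and a finite slope at distance two. Then, up to mirror image, $K$ is the pretzel knot $P(-2,3,7)$ and the slopes are $19$ and $17$.
\end{thm}

Ni and Zhang conjectured that $P(-2,3,7)$ is the only hyperbolic knot with two finite slopes at distance two, and reduced the problem to seventeen pairs of slopes. Theorem~\ref{thm:Dist2} settles the thirteen pairs that contain a cyclic slope. We do not treat the other four.

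A finite slope has type {\bf T} or {\bf I} if the filling is Seifert fibered over $S^2(2,3,3)$ or $S^2(2,3,5)$, respectively. For type {\bf T} we need neither $S^3$ nor Floer homology.

\begin{thm}\label{thm:T}
If $M$ has a slope with finite cyclic filling group and a {\bf T}-type slope at distance two, then $M$ is the sister of the figure-eight knot exterior.
\end{thm}

The strategy is as follows. The two slopes determine a function $w$ on the canonical curve of characters, and Culler--Shalen theory shows that $w$ has degree one or two. In degree one, a dilogarithm identity forces $M$ to have minimal volume. In degree two, the curve has an equation $\zeta\pm\zeta^{-1}=f(w)$. The existence of the volume function then forces $|f|$ to be large, on average, along the real axis. Arcs of $SU(2)$ characters, located by the Alexander polynomial, make $|f|$ too small.

Our use of character varieties builds on \cite{CGLS,BZ1,BZ2,NZ}. Dunfield \cite{Dun} earlier combined Culler--Shalen theory with the volume of representations to study cyclic surgeries. The exact form $\eta$ used below comes from \cite{CCGLS}, and its relation to the dilogarithm and to Mahler measure is developed in \cite{BRD,GM}. The list of pairs in \cite{NZ} rests on \cite{LN,Gu,Greene}, and so partly on computer searches. The numerical estimates added here can be checked with a calculator.

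Section~\ref{sect:Pre} collects facts about character varieties. In Section~\ref{sect:Strat} we construct $w$, prove Theorem~\ref{thm:T}, and reduce the other theorems to the case of degree two. Section~\ref{sect:Real} describes the real points of the curve in that case, Section~\ref{sect:Ineq} proves two inequalities, and Section~\ref{sect:Cases} applies them.

\section{Preliminaries on character varieties}\label{sect:Pre}

From now on $\pi_1(M(\mu))$ is finite cyclic, $\alpha$ has type {\bf T} or {\bf I}, and $\Delta(\mu,\alpha)=2$. We regard slopes as primitive elements of $\pi_1(\partial M)$. Neither filling is Haken or reducible, so neither $\mu$ nor $\alpha$ is a boundary slope \cite[Theorem~2.0.3]{CGLS}.

By a {\it curve} we mean a one-dimensional component $Z$ of the $SL_2(\C)$ character variety of $M$ which contains an irreducible character, and on which some peripheral trace is nonconstant. Let $\tilde Z$ be its smooth projective model. A lift of the holonomy lies on a curve $X_0$. On a cover of $\tilde Z$ of degree at most two, each $\delta\in\pi_1(\partial M)$ has an eigenvalue $e_\delta$, multiplicative in $\delta$. Put
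$$S_\delta=e_\delta-e_\delta^{-1}.$$
Then $S_\mu\not\equiv0$, and the ratios $S_\delta/S_\mu$ are rational functions on $\tilde Z$.

The group $\pi_1(M(\alpha))$ has exactly one irreducible $SL_2(\C)$ character in type {\bf T}, and exactly two in type {\bf I}. (See \cite[Lemma~5.3]{BZ1}; lifts from $PSL_2(\C)$ exist and are unique because $|H_1(M(\alpha))|$ is odd.) We call these the {\it finite characters}. They are unitary, and in type {\bf I} they are exchanged by $\sqrt5\mapsto-\sqrt5$.

\begin{lem}\label{lem:Smooth}
A finite character lies on at most one curve. It is a smooth point of that curve, with local coordinate $e_\alpha-1$.
\end{lem}
\begin{proof}
Let $\rho$ be the representation. The matrix $\rho(\mu)$ has finite order, and it is not central since $\pi_1(M(\mu))$ is cyclic. So $e_\alpha$ is analytic near the character. A class in $H^1(M;\mathrm{Ad}\,\rho)$ killed by $de_\alpha$ is represented by a cocycle vanishing on $\alpha$. It therefore comes from $H^1(\pi_1(M(\alpha));\mathrm{Ad}\,\rho)=0$. Thus $de_\alpha$ is injective on the Zariski tangent space.
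\end{proof}

\begin{lem}\label{lem:CS}
Let $Z$ be a curve and $P\in\tilde Z$.
\begin{enumerate}
\item If some peripheral trace has a pole at $P$, then $\tr\mu$ and $\tr\alpha$ both do.
\item Otherwise every $S_\delta/S_\mu$ is finite at $P$, and $S_\alpha/S_\mu$ vanishes at $P$ only if $P$ is the character of an irreducible $\rho$ with $\rho(\alpha)=\pm I$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) holds because $\mu$ and $\alpha$ are not boundary slopes \cite[Proposition~1.3.9]{CGLS}.

Suppose that $P$ is an ideal point. We use \cite[Proposition~1.6.1]{CGLS}, see \cite[Section~4]{BZ2} for arbitrary curves: if $\delta$ is a slope but not a boundary slope, and $S_\delta^2$ vanishes at $P$ to higher order than some $S_{\delta'}^2$, then $M(\delta)$ contains a closed incompressible surface. This is impossible for $\delta=\mu,\alpha$, which gives (2).

If $P$ is not ideal, represent a branch at $P$ by an irreducible $\rho$ with entries in $\C[[t]]$, after a finite extension. By Ribet's lemma \cite[Proposition~2.1]{Ribet}, we can choose the lattice so that the reduction $\bar\rho$ is either irreducible or not semisimple. Then $\bar\rho(\mu)\ne\pm I$. Claim (2) now follows from
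$$\rho(\delta)-\rho(\delta)^{-1}=(S_\delta/S_\mu)\big(\rho(\mu)-\rho(\mu)^{-1}\big),$$
since $\bar\rho(\alpha)=\pm I$ makes the image of $\bar\rho$ finite, hence $\bar\rho$ semisimple.
\end{proof}

For rational functions $F,G$, let
$$\eta(F,G)=\log|F|\,d\arg G-\log|G|\,d\arg F.$$
This closed form is bilinear and skew. The Bloch--Wigner dilogarithm $D$ is continuous on $\mathbb P^1$, and satisfies $dD(F)=\eta(F,1-F)$ and $D(\bar F)=-D(F)$. Its maximum is $v_3$, the volume of the regular ideal tetrahedron.

The volume of representations is a function $V$ on the non-ideal part of the eigenvalue cover of $\tilde X_0$. For any basis $\delta,\delta'$ of $\pi_1(\partial M)$ it satisfies
\begin{equation}\label{eq:Schlafli}
dV=\pm2\eta(e_\delta,e_{\delta'}).
\end{equation}
It equals $\pm\Vol(M)$ at the holonomy and vanishes at a finite character. See \cite[Section~4]{CCGLS} and \cite[Section~2.5]{Dun}.

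Suppose now that $M$ is the exterior of $K\subset S^3$. A reducible character has longitude eigenvalue $1$; let $\omega$ be its meridian eigenvalue. If it lies on a curve, then $\Delta_K(\omega^2)=0$ \cite[Section~6]{CCGLS}. There is a partial converse.

\begin{lem}\label{lem:Red}
If $K$ is fibered and $\omega^2$ is a simple root of $\Delta_K$, then the reducible character is a smooth point of a curve.
\end{lem}
\begin{proof}
By \cite[Theorem~1.2]{HPS}, it is a smooth point of a one-dimensional component containing irreducible characters. We must find a nonconstant peripheral trace.

Represent the branch by $\rho$ over $\C[[t]]$, with diagonal meridian. After a finite extension and a diagonal conjugation, the upper right entries and the lower left entries generate the same ideal $(t^n)$, with $n\ge1$. The diagonal entries are homomorphisms modulo $t^{2n}$. So on the group of the fiber $F$,
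$$\rho\equiv I+t^n\begin{pmatrix}0&B\\C&0\end{pmatrix}\pmod{t^{n+1}},$$
where $B,C\in H^1(F;\C)$ are nonzero eigenvectors of the monodromy with eigenvalues $\omega^{\pm2}$. These eigenvalues are simple, so $\langle B\cup C,[F]\rangle\ne0$. Writing the longitude as a product of commutators, we find that its eigenvalues are $1\pm t^{2n}\langle B\cup C,[F]\rangle+O(t^{2n+1})$.
\end{proof}

\section{The strategy of our proof}\label{sect:Strat}

Since $\Delta(\mu,\alpha)=2$, there is a basis $\beta,\gamma$ of $\pi_1(\partial M)$ with
$$\alpha=\gamma+\beta,\qquad\mu=\gamma-\beta.$$
Replacing $\mu$ by $-\mu$ exchanges $\beta$ and $\gamma$. Write $u=e_\beta$, $v=e_\gamma$ and $m=e_\mu=v/u$, and define
$$w=S_\beta/S_\gamma,\qquad z=S_\mu/S_\gamma.$$
Direct computation gives
\begin{gather}
w/m+zu=1,\qquad wm+z/u=1,\qquad z^2=1+w^2-w\tr\mu,\label{eq:Id}\\
\frac{1-w}{1+w}=\frac{(m-1)(uv+1)}{(m+1)(uv-1)}
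=\frac{S_\mu}{S_\alpha}\cdot\frac{\tr\alpha+2}{\tr\mu+2}
=\frac{S_\alpha}{S_\mu}\cdot\frac{\tr\mu-2}{\tr\alpha-2}.\label{eq:G}
\end{gather}
At the holonomy, $\pm w$ is the cusp shape and $\tr\mu=\pm2$. So there
\begin{equation}\label{eq:Hol}
w\notin\R,\qquad z=\pm1\pm w.
\end{equation}

\begin{lem}\label{lem:Degree}
Suppose that $w$ takes a value in $\C^*$ on a curve $Z$. Then $w$ is nonconstant on $\tilde Z$, and $z$ has zeros and poles only over $w=0,\infty$. The degree of $w$ is the number of finite characters on $Z$, and these form the fiber $w=-1$.
\end{lem}
\begin{proof}
At a pole of a peripheral trace, each of $m$ and $uv$ tends to $0$ or $\infty$, by Lemma~\ref{lem:CS}. So (\ref{eq:G}) tends to $\pm1$, and $w\in\{0,\infty\}$. Such a pole exists, so $w$ is nonconstant. At a point with $w\in\C^*$, the function $1/z$ is finite by Lemma~\ref{lem:CS}, and $z$ is finite by (\ref{eq:Id}).

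Let $w(P)=-1$, so that (\ref{eq:G}) has a pole at $P$. Suppose $S_\alpha/S_\mu\ne0$ at $P$. Then $\tr\mu=-2$ and $\tr\alpha=2$. But $S_\mu=0$ implies $S_\beta=0$ by Lemma~\ref{lem:CS}, so $e_\alpha=mu^2=-1$, a contradiction. Hence $P$ is an irreducible character with $\rho(\alpha)=\pm I$ and $m\ne\pm1$. By (\ref{eq:G}) the sign is $+$. Conversely, (\ref{eq:G}) has a simple pole at each finite character, by Lemma~\ref{lem:Smooth}.
\end{proof}

Let $X=\tilde X_0$. By (\ref{eq:Hol}), Lemma~\ref{lem:Degree} applies to it. Put $B=D(w/m)+D(wm)$. By (\ref{eq:Id}),
\begin{equation}\label{eq:Dilog}
dB=\eta(w/m,zu)+\eta(wm,z/u)=2\eta(w,z)-2\eta(m,u).
\end{equation}
Together with (\ref{eq:Schlafli}), this shows that $\eta(z,w)$ has no periods on a finite branched cover. Hence
\begin{equation}\label{eq:Exact}
\eta(z,w)\text{ is exact on }w^{-1}(\C^*)\subset X.
\end{equation}

\begin{lem}\label{lem:DegOne}
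If $w$ has degree one on $X$, then $M$ is the sister of the figure-eight knot exterior.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:Degree}, $z=cw^k$. So $\eta(z,w)=\log|c|\,d\arg w$, which vanishes by (\ref{eq:Exact}). By (\ref{eq:Schlafli}) and (\ref{eq:Dilog}), $V\pm B$ is constant. At the finite character, $V=0$ and $B=D(-\bar m)+D(-m)=0$. At the holonomy we conclude that
$$\Vol(M)=2|D(\pm w)|\le2v_3.$$
By Cao and Meyerhoff \cite{CM}, $M$ is the figure-eight knot exterior or its sister. The former has no finite filling other than $S^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:T}]
There is only one finite character, so $w$ has degree one.
\end{proof}

For type {\bf I} we will prove the following. Here $[p_1,q_1;p_2,q_2]$ is the $(p_1,q_1)$ cable of the torus knot $T(p_2,q_2)$. The last three columns of the table are explained in Section~\ref{sect:Real}.

\begin{prop}\label{prop:I}
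No hyperbolic knot $K$ has a cyclic slope $\mu$, an {\bf I}-type slope $\alpha$, and the Alexander polynomial of $K_0$, for a triple $(\alpha,\mu,K_0)$ in this table.
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
case&$(\alpha,\mu)$&$K_0$&$\gamma$&order of $m$&$(u,v)$\\
\hline
A&$(43/2,\infty)$&$[11,2;3,2]$&$22$&$24$&$(m^{-3},m^{-2})$\\
A&$(53/2,\infty)$&$[13,2;3,2]$&$26$&$24$&$(m^{-3},m^{-2})$\\
\hline
B&$(103/2,\infty)$&$[17,3;3,2]$&$51$&$36$&$(-m^2,-m^3)$\\
B&$(113/2,\infty)$&$[19,3;3,2]$&$57$&$36$&$(-m^2,-m^3)$\\
\hline
C&$(77/2,\infty)$, $(37,39)$&$[19,2;5,2]$&$38$&$40$&$(m,m^2)$\\
C&$(83/2,\infty)$, $(43,41)$&$[21,2;5,2]$&$42$&$40$&$(m,m^2)$\\
\hline
\end{tabular}
\end{center}
\end{prop}

\begin{proof}[Proof of Theorems~\ref{thm:Main} and~\ref{thm:Dist2}]
We use \cite[Theorem~1.4(4)]{NZ}. Up to mirror image, two finite slopes at distance two on a hyperbolic knot $K$ form one of seventeen pairs. Each pair comes with a knot $K_0$ that has the same knot Floer homology as $K$ and the same two surgeries. The pairs are as follows.
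\begin{itemize}
\item $\{50,52\}$, $\{56,58\}$, $\{91,93\}$, $\{99,101\}$. These contain no cyclic slope.
\item $\{45/2,\infty\}$, $\{51/2,\infty\}$, $\{21,23\}$, $\{27,25\}$. These consist of a {\bf T}-type slope and a cyclic slope. Theorem~\ref{thm:T} excludes them, since the figure-eight sister has $H_1=\Z\oplus\Z/5$.
\item The eight pairs excluded by Proposition~\ref{prop:I}.
\item $\{17,19\}$, with $K_0=P(-2,3,7)$. Then $K$ has genus $5$ and a lens space surgery, so $K=K_0$ by \cite[Theorem~1.2]{SS}.
\end{itemize}
This proves Theorem~\ref{thm:Dist2}. A non-integral finite slope has distance two from the meridian \cite{BZ1}, so Theorem~\ref{thm:Main} follows.
\end{proof}

\section{The real points of the curve}\label{sect:Real}

In the rest of the paper, $K$ is a counterexample to Proposition~\ref{prop:I}. It is fibered \cite{Ni}. We choose the sign of $\mu$ so that $\gamma$ is the cabling slope $p_1q_1$ shown in the table.

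By Lemmas~\ref{lem:Degree} and~\ref{lem:DegOne}, $w$ has degree two on $X$, and $X_0$ is the only curve on which $w$ takes a value in $\C^*$. Hence $X_0$ is invariant under $\mathrm{Aut}(\C)$. It is also invariant under twisting by the nontrivial homomorphism $\pi_1(M)\to\{\pm1\}$. This twist sends $(w,z)$ to $(-w,-z)$ in cases A and C, and to $(-w,z)$ in case B. In particular, the fiber $w=1$ consists of two real points $P_1,P_2$, the twists of the finite characters.

Let $\iota$ be the involution of $X$ over $w$. By Lemma~\ref{lem:Degree}, $z\cdot(z\circ\iota)=cw^k$ with $c\in\Q^*$. The twist shows that $k=2j$ is even. The form $\eta(cw^k,w)$ is exact by (\ref{eq:Exact}), so $c=\pm1$. Set
$$\zeta=z/w^j,\qquad f=\zeta+c/\zeta\in\Q[w^{\pm1}],\qquad g=\big|\log|\zeta|\big|.$$
The function $g$ depends only on $s=w^2$, and it is subharmonic for $s\in\C^*$.

By (\ref{eq:Id}), $z(P_1)$ and $z(P_2)$ are real algebraic integers of modulus less than $2$. Their product is $c$, and an automorphism of $\C$ moving $\sqrt5$ exchanges them. Therefore
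\begin{equation}\label{eq:f1}
f(1)=\pm1\ \text{ if }c=-1,\qquad f(1)=\pm2\ \text{ if }c=1.
\end{equation}

The polynomial $\Delta_K$ is the product of $\Delta_{T(p_1,q_1)}$ and the cyclotomic polynomial $\Phi_{12}$, $\Phi_{18}$ or $\Phi_{20}$, in case A, B or C respectively. At the reducible characters coming from the first factor, $v=\pm1$ and $w=\infty$. The roots of the second factor are simple roots of $\Delta_K$. Let $\mathcal R$ be the set of reducible characters they define. The values of $m,u,v$ on $\mathcal R$ are given in the table, and they show that $w\in\C^*$ there. By Lemma~\ref{lem:Red}, $\mathcal R$ consists of smooth points of $X_0$.

Call a point of $X$ {\it unitary} if it is the character of an $SU(2)$ representation. At a unitary point with $0<w<\infty$, the number $z$ is real and nonzero, and (\ref{eq:Id}) gives
\begin{equation}\label{eq:Tri}
|1-w|\le|z|\le1+w.
\end{equation}

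\begin{lem}\label{lem:Arcs}
There are two arcs of unitary points in $X(\R)$, starting at $P_1$ and $P_2$, with disjoint interiors on which $1<w<\infty$. Each ends at a point of $\mathcal R$ or at a point with $w=\infty$, and they do not end at the same point of $\mathcal R$. The same holds with $0<w<1$ and $w=0$.
\end{lem}
\begin{proof}
The irreducible unitary points are open in the $1$--manifold $X(\R)$, and the unitary points are compact. Leave $P_i$ in the direction of increasing $w$, and continue through irreducible unitary points for as long as $1<w<\infty$. If the lemma fails, we obtain an embedded arc of unitary points from $P_1$ to $P_2$, with $1<w<\infty$ in its interior.

Twist this arc so that it joins the two finite characters. Lift it to a piecewise smooth path $\rho_t$ of $SU(2)$ representations, and write $u=e^{i\pi a}$, $v=e^{i\pi b}$ with $a,b$ continuous. In the interior of the path, none of $a$, $b$, $a\pm b$ is an integer. So $(a,b)$ stays in a triangle of area $1/4$, and both ends lie on its side $a+b=\mathrm{const}$. Close the path along that side.

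The pair $(w,|z|)$ is a coordinate system on the open triangle, and the path takes each value of $w$ at most twice there. So the winding numbers of the closed path are $0$ or $\pm1$. The formula of Kirk and Klassen \cite[Theorem~4.2]{KK} for Chern--Simons invariants of $M(\alpha)$ gives
$$cs(\rho_1)-cs(\rho_0)\equiv\pm\frac12\oint a\,db\pmod\Z,\qquad\Big|\frac12\oint a\,db\Big|\le\frac18.$$

On the other hand, both invariants lie in $\frac1{120}\Z/\Z$, because the images of $\rho_0$ and $\rho_1$ have order $120$. The Poincar\'e sphere covers $M(\alpha)$ with degree prime to $30$. On it the two invariants are $1/120$ and $49/120$, up to a common sign \cite{FS}. So $cs(\rho_1)-cs(\rho_0)$ has order $5$ in $\R/\Z$, a contradiction. The proof for $0<w<1$ is the same.
\end{proof}

Thus, as $w$ moves away from $1$ in either direction, both points of the fiber are unitary until we meet the first point of $\mathcal R$. At least one is unitary until we meet the second.

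\section{Two inequalities}\label{sect:Ineq}

Write $x=\log|s|$. A bar denotes the mean over the circle $|s|=e^x$. In an integral over $x$, an unbarred function is evaluated at $s=e^x>0$.

\subsection{A lower bound on the real axis}

\begin{prop}\label{prop:Sum}
There are $N_\pm\ge0$ such that, with $L=\max\{N_+x,-N_-x\}$, the difference $g-L$ decays exponentially as $x\to\pm\infty$. Moreover,
\begin{equation}\label{eq:Sum}
\int_{-\infty}^\infty(g^2-L^2)\,dx\ \ge\ 4\int_{-\infty}^\infty\big(\overline{g^2}-L^2\big)\,dx,
\end{equation}
and the integrand on the right is nonnegative.
\end{prop}
\begin{proof}
Put $w=e^{a+i\theta}$ and $b=\log|\zeta|$, so that $x=2a$ and $g=|b|$. By (\ref{eq:Exact}), $\eta(\zeta,w)=dW$ for some function $W$. The form changes sign under $\iota$, so we may assume $W\circ\iota=-W$. It also changes sign under complex conjugation, which commutes with $\iota$. Hence $W$ is odd under conjugation, and vanishes at real points. The Cauchy--Riemann equations give
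\begin{equation}\label{eq:CR}
W_\theta=b-ab_a,\qquad W_a=ab_\theta.
\end{equation}

Near a point over $w=0$ or $\infty$, we have $b=na+b_0+O(e^{-|a|/2})$. Since $W$ is single-valued, $b_0=0$ and $W$ has a limit at the point. This proves the first claim. If $n\ne0$, the other point of the fiber has slope $-n$, so both points are real and the limit of $W$ is $0$. In all cases $bW/a\to0$ as $a\to\pm\infty$. Also $\bar g$ is convex and asymptotic to $L$, so $\overline{g^2}\ge\bar g^2\ge L^2$.

The functions $b$ and $W$ are smooth and odd under $\iota$. So $b^2$, $bW$ and $W^2$ are locally Lipschitz functions of $w\in\C^*$, and $Wb_a$ is locally bounded. From (\ref{eq:CR}),
$$\partial_\theta\big(b^2-W^2/a^2\big)=\partial_a(2bW/a),\qquad 2bW=\partial_\theta(W^2)+2aWb_a.$$
For $\epsilon>0$ define
$$J_\epsilon(\theta)=\int_{|a|>\epsilon}\Big(b^2-L^2-\frac{W^2}{a^2}\Big)da+\frac{W^2(\epsilon,\theta)+W^2(-\epsilon,\theta)}{\epsilon}.$$
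The two identities give
$$J_\epsilon'(\theta)=2(Wb_a)(-\epsilon,\theta)-2(Wb_a)(\epsilon,\theta).$$
This is bounded, and tends to $0$ almost everywhere as $\epsilon\to0$. So $J_\epsilon(0)$ differs from the mean $\overline{J_\epsilon}$ by $o(1)$.

The function $W$ is smooth and vanishes at $P_1$ and $P_2$. Therefore
$$\limsup_{\epsilon\to0}J_\epsilon(0)\le\int\big(b^2(a,0)-L^2\big)\,da.$$
To compute the mean, put $Q=\overline{W^2}$ and $\varphi=\overline{b^2}-L^2$. By (\ref{eq:CR}), and since $a(L^2)'=2L^2$,
$$Q'/a=2\,\overline{Wb_\theta}=-2\,\overline{bW_\theta}=-2\varphi+a\varphi'.$$
Two integrations by parts now give
$$\overline{J_\epsilon}=\int_{|a|>\epsilon}(\varphi-Q'/a)\,da\longrightarrow\int(3\varphi-a\varphi')\,da=4\int\varphi\,da.\qedhere$$
\end{proof}

In particular, if $N_+>0$, then the leading term of $f$ is $\pm w^{2N_+}$. If $N_->0$, its lowest term is $\pm w^{-2N_-}$.

\subsection{An upper bound on the real axis}

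Fix an interval $[r,R]$ with $0\le r<R$ and $R\ge2$. Let $c_0$ be its midpoint and $h$ half its length. Define $y_0,y_1\ge0$ by
$$h\cosh y_0=c_0,\qquad h\cosh y_1=c_0+9/5,$$
and fix $\chi\ge(\sinh y_1)/y_1$. For $s\ge R$, write $s=c_0+h\cosh\ell$ with $\ell\ge0$, and put
$$\Theta_\lambda=\frac{\sinh\ell}{\cosh\ell+\lambda},\qquad\sigma=\log(2s/h)-\ell.$$

Let $p$ be subharmonic on $\C^*$, with Riesz measure $\nu$. Assume that $p\le C$ on $[r,R]$, that $p=Nx+o(1)$ at $\infty$, and that $p\le-N'x+O(1)$ at $0$, where $N,N'\ge0$. If $r=0$, assume that $p$ is subharmonic on $\C$ and $N'=0$. Set
\begin{align*}
e(x)&=\bar p-Nx=\int\max\{0,\log|\xi|-x\}\,d\nu(\xi),\\
E(s)&=\int_{|\xi|>9/5}\log\frac{s+|\xi|}{s+9/5}\,d\nu(\xi).
\end{align*}

\begin{lem}\label{lem:Green}
For $s\ge R$ we have $p\le Nx+U_0+E$, where
$$U_0=\big(C+N\log(2/h)\big)(1-\Theta_\chi)+N'y_0(\Theta_1-\Theta_\chi)-N\sigma.$$
\end{lem}
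\begin{proof}
Let $G$ be the Green function of $\mathbb P^1\setminus[r,R]$. By the maximum principle,
$$H=C+NG(\cdot,\infty)+N'G(\cdot,0)-p$$
is nonnegative and superharmonic there, with $H(\infty)=C+N\log(2/h)+N'y_0$.

For a point $\xi$, let $y=G(\xi,\infty)$. The Joukowski map identifies our domain with the exterior of the unit disc, and shows that
\begin{equation}\label{eq:Gbound}
G(s,\xi)\ge\log\frac{1+e^{\ell+y}}{e^\ell+e^y}=\int_0^y\Theta_{\cosh y'}\,dy'.
\end{equation}
Equality holds for $\xi=0$. So $G(s,0)\le y_0\Theta_1$, while $G(s,\infty)=\ell$.

The function $\Theta_\lambda$ is convex and decreasing in $\lambda$. Hence (\ref{eq:Gbound}) is at least $y\Theta_\chi$ when $y\le y_1$. For $y'>y_1$,
$$\Theta_\chi-\Theta_{\cosh y'}\le\frac{\cosh y'-1}{\cosh\ell+\cosh y'}\le\frac d{dy'}\log(s+h\cosh y'-c_0).$$
Since $|\xi|\ge h\cosh y-c_0$, we obtain for every $\xi$
$$G(s,\xi)\ge y\Theta_\chi-\max\Big\{0,\log\frac{s+|\xi|}{s+9/5}\Big\}.$$
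Decompose $H$ into a Green potential and a nonnegative harmonic function. By Harnack's inequality, the value of the latter at $s$ is at least $\Theta_1\ge\Theta_\chi$ times its value at $\infty$. So $H(s)\ge\Theta_\chi H(\infty)-E(s)$, which gives the claim.
\end{proof}

\begin{lem}\label{lem:Tail}
If $0\le g\le N_+x+U+E$ for $s\ge R$, where $U$ is any function, then
$$\int_{\log R}^\infty(g^2-L^2)\,dx\le\int_{\log R}^\infty\Big(2LU+\frac32U^2\Big)dx+4\int_0^\infty(2Le+e^2)\,dx.$$
\end{lem}
\begin{proof}
We have $g^2-L^2\le2LU+\frac32U^2+2LE+3E^2$. So it suffices to show
\begin{equation}\label{eq:E}
\int_{\log2}^\infty xE\,dx\le4\int_0^\infty xe\,dx,\qquad\int_{\log2}^\infty E^2dx\le\frac43\int_0^\infty e^2dx.
\end{equation}
Put $t_1=\log(9/5)$ and $\kappa(t)=1/(1+e^{-t})$. Then
$$E=-\int_{t_1}^\infty e'(t)\kappa(t-x)\,dt.$$

The first inequality in (\ref{eq:E}) follows from $\int_{t_1}^tF\le\frac23t^3$ for $t\ge t_1$, where
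$$F(t)=\int_{\log2}^\infty x\kappa(t-x)\,dx=\frac{t^2}2+\frac{\pi^2}6+\Li(-e^{-t})-\int_0^{\log2}x\kappa(t-x)\,dx.$$
For $t_1\le t\le1.05$, the last two terms are at most $-0.319$ and $-0.113$. So $F\le t^2/2+1.22$ there. The claim holds in this range because $t^3/2+t_1^3/6-1.22(t-t_1)$ has minimum greater than $0.01$ on $t>0$. For $t\ge1.05$ we have $F\le t^2/2+\pi^2/6\le2t^2$, so the claim persists.

For the second inequality, integrate by parts:
$$E=e(t_1)\kappa(t_1-x)+\int_{t_1}^\infty e(t)\kappa'(t-x)\,dt.$$
Since $e$ is nonincreasing, the squared norm of the first term in $L^2(\log2,\infty)$ is at most
$$e(t_1)^2\Big(\log2-\frac12\Big)\le\frac13\int_0^{t_1}e^2.$$
By Young's inequality, that of the second term is at most $\int_{t_1}^\infty e^2$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{lem}\label{lem:Sym}
Suppose that $g\le C$ on $[1/3.8,\,3.8]$, and put
$$A_+=\max\{0,\ 1.19C+0.172N_--0.853N_+\}.$$
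Then
$$\int_{\log3.8}^\infty(g^2-L^2)\,dx\le4.22N_+A_++1.04A_+^2+4\int_0^\infty\big(\overline{g^2}-L^2\big)\,dx.$$
The same holds at $s=0$, with $+$ and $-$ exchanged.
\end{lem}
\begin{proof}
Take $p=g$ and $R=1/r=3.8$. Then $c_0=2.0315\ldots$, $h=1.7684\ldots$, $\log(2/h)<0.1231$ and $y_0<0.5391$, and we may take $\chi=1.365$. With $\tau=e^{-\ell}$,
$$1-\Theta_\chi=\frac{2.73\tau+2\tau^2}{1+2.73\tau+\tau^2},\qquad\sigma=\log\Big(1+\frac{2c_0}h\tau+\tau^2\Big).$$
Using $\log(1+q)\ge2q/(2+q)$ with $q=2.297\tau+\tau^2$ and comparing coefficients, we get $1-\Theta_\chi\le1.19\sigma$. Also $\Theta_1-\Theta_\chi\le(1-1/\chi)(1-\Theta_\chi)$. Hence $U_0\le A_+\sigma$.

The function $\sigma$ is the mean of $-\log(1-\xi/s)$ for the equilibrium measure of $[r,R]$. So it is a power series in $1/s$ with nonnegative coefficients and first term $c_0/s$. Since $\sigma(R)<1.459$, it follows that $\sigma\le2.04/s+13.4/s^2$. This gives
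$$2\int_{\log R}^\infty x\sigma\,dx\le4.22,\qquad\frac32\int_{\log R}^\infty\sigma^2dx\le1.04.$$
Apply Lemma~\ref{lem:Tail} with $U=A_+\sigma$, and use $\overline{g^2}\ge(L+e)^2$.
\end{proof}

\section{The case when $w$ has degree two}\label{sect:Cases}

We now prove Proposition~\ref{prop:I}. On $\mathcal R$ we write $m=e^{i\theta}$, and we list only the points with $w>0$. We will use
$$\tfrac13(\log2)^3>0.111,\qquad\tfrac13(\log3.8)^3>0.793,\qquad\log3.8<1.3351.$$

\subsection{Case A}

On $\mathcal R$ we have $w=\sin3\theta/\sin2\theta$ and $z=-1/(2\cos\theta)$. This gives two points, both over $w=\sqrt2$, with $z=(\sqrt2\pm\sqrt6)/2$. Hence $c=-1$, $j=0$ and $f(\sqrt2)=\sqrt2$. By Lemma~\ref{lem:Arcs}, all points over $0<w\le\sqrt2$ are unitary. So in this range (\ref{eq:Tri}) gives
\begin{equation}\label{eq:Abound}
g\le\log(1+w),\qquad|f|\le\frac{w(2+w)}{1+w}\le\frac32w^{5/6}.
\end{equation}
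(The function $w^{1/6}(2+w)/(1+w)$ attains its maximum on $(0,2]$ at $w=1$.)

Thus $N_-=0$. Since $f$ is odd, $f=\pm w\,q(s)$ for a monic polynomial $q$ of some degree $n$, and $N:=N_+=n+\frac12$. By (\ref{eq:f1}), $q(1)=\pm1$. Also $q(2)=\pm1$. We have $\int_{-\infty}^{\log2}\log^2(1+e^{x/2})\,dx<1.04$, so
\begin{equation}\label{eq:Aslit}
\int_{-\infty}^{\log2}(g^2-L^2)\,dx\le1.04-0.111N^2.
\end{equation}
For $s>0$ we have $g=\operatorname{arcsinh}(|f|/2)$. So $|f|\le y$ implies $g\le\log y+y^{-2}$. Put $t=1/s$. All integrals over $x\ge\log2$ below are computed from
$$\int_{\log2}^\infty t^kdx=\frac1{2^kk},\qquad\int_{\log2}^\infty xt^kdx=\frac1{2^k}\Big(\frac{\log2}k+\frac1{k^2}\Big).$$

\medskip\noindent{\bf Suppose that $n\le4$.} If $n=0$, then $z^2\pm wz=1$, which contradicts (\ref{eq:Hol}). If $n=1$, then $q(2)-q(1)=1$, which is impossible. For $n=2,3,4$ we claim that $|f|\le e^{L+U}$ for $s\ge2$, where respectively
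$$U=-t,\qquad U=0,\qquad U=1.1t-5.95t^2.$$
Note that $|q(0)|\le2$ by (\ref{eq:Abound}). If $n=2$, this leaves only $q=s^2-s-1$ and $q=s^2-3s+1$, and both satisfy $|q|\le s^2-s$.

For $n=3,4$, let $I$ be the polynomial of degree at most two agreeing with $q$ at $0,1,2$. Then $|I|\le2.5s^2-5.5s+2$ for $s\ge2$. If $n=3$, then $|q|\le s(s-1)(s-2)+|I|\le s^3$.

If $n=4$, write $q=s(s-1)(s-2)(s+k)+I$. By (\ref{eq:Abound}), $|q(\frac12)|\le1.586$ and $|q(\frac32)|\le1.45$. These give
$$\Big|\tfrac38(k+\tfrac12)+\tfrac34q(1)\Big|\le2.461,\qquad\Big|\tfrac38(k+\tfrac32)-\tfrac34q(1)\Big|\le2.075.$$
For either value of $q(1)$ we get $-5.1\le k\le4.1$. So for $s\ge2$,
$$|q|\le s(s-1)(s-2)(s+4.1)+|I|\le s^4(1+1.1t-5.95t^2),$$
which proves the claim.

In each case $y=e^{L+U}\ge3$. Hence $g^2\le(L+U)^2+1/y$, and $\int_{\log2}^\infty dx/y\le0.12$. The integral $\int_{\log2}^\infty(2LU+U^2)\,dx$ is at most $-4$, $0$ and $0.56$ for $n=2,3,4$. By (\ref{eq:Aslit}), the left side of (\ref{eq:Sum}) is then at most $-3.5$, $-0.19$ and $-0.5$. This is a contradiction.

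\medskip\noindent{\bf Suppose that $n\ge5$.} Apply Lemma~\ref{lem:Green} to $p=\log|f|-\frac5{12}x$ and $[r,R]=[0,2]$. We may take $C=\log\frac32$ and $\chi=1.55$. The slope of $p$ at $\infty$ is $N_1=N-\frac5{12}$, and $C+N_1\log2\le0.773N_1$ because $N\ge5.5$. Write
$$\delta=1-\sqrt{1-2t}=t+\tfrac12t^2+\delta_3,\qquad\delta_3\ge\tfrac12t^3+\tfrac58t^4.$$
For $0<t\le\frac12$,
\begin{align*}
1-\Theta_\chi&=\frac{0.55t+\delta}{1+0.55t}\le1.55t-0.276t^2+\delta_3,\\
\sigma&=-2\log(1-\delta/2)\ge\delta+\tfrac14\delta^2=t+\tfrac34t^2+\tfrac32\delta_3.
\end{align*}
Therefore
$$U_0\le U_1:=N_1(0.2t-0.96t^2-0.36t^3-0.45t^4).$$
Since $U_1\ge-0.214N$, we have $L+U_1\ge3.5x$. So $e^{-2(L+U_1)}\le t^7\le0.03N_1t^4$. It follows that $g\le L+N_1\psi+E$, where
$$\psi=0.2t-0.96t^2-0.36t^3-0.42t^4.$$
We compute $\int_{\log2}^\infty x\psi\,dx<0.0046$ and $\int_{\log2}^\infty\psi^2dx<0.0073$. Now Lemma~\ref{lem:Tail} and (\ref{eq:Aslit}) give
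\begin{equation}\label{eq:Aupper}
\int_{-\infty}^\infty(g^2-L^2)\,dx\le1.04-0.09N^2+4\int_0^\infty(2Le+e^2)\,dx.
\end{equation}

Here $L+e=\overline{\log|f|}$ for $x\ge0$, and we must compare this with $\overline{g^2}$. Define $\Psi(\log(2\cosh b))=b^2$ for $b\ge0$, and $\Psi=0$ on $(-\infty,\log2]$. This function is nondecreasing and convex. Since $|f|\le2\cosh g$, Jensen's inequality gives $\overline{g^2}\ge\Psi(L+e)$.

We claim that $a^2-\Psi(a)\le1.5e^{-a}$ for $a\ge0$. This is clear for $a\le\log2$. For $a=\log(2\cosh b)$, put $\tau=e^{-2b}$. Then
\begin{align*}
e^a(a^2-b^2)&=e^b(1+\tau)\log(1+\tau)\big(2b+\log(1+\tau)\big)\\
&\le(2\log2)\,e^{-b}(2b+\log2)<1.5.
\end{align*}
So the right side of (\ref{eq:Sum}) is at least $4\int_0^\infty(2Le+e^2)\,dx-6/N$. With (\ref{eq:Aupper}), this gives
$$0.09N^2\le1.04+6/N,$$
which is false for $N\ge5.5$.

\subsection{Case B}

On $\mathcal R$ we have $w=\sin2\theta/\sin3\theta$ and $z=-\sin\theta/\sin3\theta$. The three points satisfy $z^3-3z-1=0$ and $s=z^2-z$. They are approximately
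$$(w,z)=(0.684,-0.347),\qquad(1.286,1.879),\qquad(1.970,-1.532).$$
Their $s$--coordinates are the roots of $\Pi(s)=s^3-6s^2+9s-3$. By Lemma~\ref{lem:Arcs}, both points of the fiber are unitary for $w$ between the first two values. At least one is unitary for $w$ between $0$ and the third.

Between the first two values, the fibers are real and $z\ne0$. Both signs of $z$ occur there, so $c=-1$. Apply (\ref{eq:Tri}) to the other point over $w\approx0.684$. This gives $0.109\le w^{2j}\le0.585$, so $j=1$ or $2$. As $w\to0$, the unitary point has $|z|\to1$. Hence $N_-=j/2$, and $F=w^jf$ is a polynomial in $s$ with $F(0)=\pm1$. Also $F(1)=\pm1$ by (\ref{eq:f1}).

Evaluating $F=z-s^j/z$ on $\mathcal R$, we find a polynomial $Q$ with
$$F=1+\Pi Q\quad(j=1),\qquad F=(s-1)^2+\Pi Q\quad(j=2).$$
If $Q\ne0$, its leading coefficient is $\pm1$ by Proposition~\ref{prop:Sum}. We claim that $\deg Q\ge2$. Note that $\Pi(0)=-3$ and $\Pi(1)=1$.
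\begin{itemize}
\item If $Q=0$ and $j=1$, then $z^2-z=w^2$, which contradicts (\ref{eq:Hol}). If $Q=0$ and $j=2$, then $F(1)=0$.
\item The value of $F(0)$ forces $Q(0)\in\{0,\frac23\}$. So $Q\ne\pm1$.
\item If $\deg Q=1$, the values of $F(0)$ and $F(1)$ force $j=2$ and $Q=\pm s$. Then $F(3)\in\{-5,13\}$. However, the unitary arc with $w>1$ and $z<0$ cannot end at the second point of $\mathcal R$, so it passes over $w=\sqrt3$. There (\ref{eq:Tri}) gives $0<z-9/z<12$, a contradiction.
\end{itemize}
Therefore $N_+=\deg F-j/2\ge4$.

By (\ref{eq:Tri}), $g\le\log((1+w)/w^j)$ for $w$ between $0$ and the second value. For $w<0.685$ this uses $w^j/(1-w)\le(1+w)/w^j$. Between the second and third values, $g\le\log\max\{2,w^2/(w-1)\}$. In particular, $g\le1.76$ on $[1/3.8,\,3.8]$. Moreover,
\begin{align*}
\int_{-\infty}^0(g^2-L^2)\,dx&\le2\int_0^1\big(-2j\log w+\log(1+w)\big)\log(1+w)\,\frac{dw}w\\
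&=\Big(3j+\frac12\Big)\sum_{k\ge1}k^{-3}<7.82.
\end{align*}
With $C=1.76$, we have $A_+=0$ in Lemma~\ref{lem:Sym}. So (\ref{eq:Sum}) gives
$$0.793N_+^2\le7.82+1.76^2\log3.8<11.96.$$
This contradicts $N_+\ge4$.

\subsection{Case C}

On $\mathcal R$ we have $z=w=1/(2\cos\theta)$. The four values of $w$ are approximately
$$0.506,\qquad0.561,\qquad1.101,\qquad3.196,$$
and their squares are Galois conjugate. Both points of the fiber are unitary for $w$ between the middle two values. At least one is unitary for $w$ between the outer two.

Apply (\ref{eq:Tri}) to both points over $w\approx0.561$. This gives $0.43\le w^{2j-1}\le1.57$, so $j=1$. Thus $\zeta=1$ on $\mathcal R$, and $f$ is a Laurent polynomial in $s$. In particular $N_\pm$ are integers.

If $c=-1$, then one of the unitary arcs with $w<1$ has $\zeta<0$. It must run to $w=0$, where $|z|\to1$. This gives $N_-=\frac12$, which is impossible. So $c=1$, both arcs have $\zeta>0$, and $f(1)=2$ by (\ref{eq:f1}).

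The two arcs do not end at the same point of $\mathcal R$, so $w$ is unramified over $w\approx0.561$. It is also unramified over $w=1$. Hence $f-2=(\zeta-1)^2/\zeta$ has a multiple zero at both places. As $f$ has rational coefficients, $f-2$ has at least ten zeros $s\in\C^*$, counted with multiplicity. It is not identically zero, by (\ref{eq:Hol}). Therefore
$$N_++N_-\ge10.$$

By (\ref{eq:Tri}), $g\le\log((1+w)/w)$ between the middle two values. Between the outer two,
$$g\le\log\max\Big\{\frac{1+w}w,\frac w{|1-w|}\Big\}.$$
So $g\le2.4$ on $[1/3.8,\,3.8]$. Apply Lemma~\ref{lem:Sym} at both ends, with $C=2.4$. Let $N\le N'$ be the two numbers $N_\pm$. Since $N'\ge5$, the constant $A_\pm$ at the end with slope $N'$ vanishes. So (\ref{eq:Sum}) gives
\begin{equation}\label{eq:C}
0.793(N^2+N'^2)\le15.4+4.22NA+1.04A^2,
\end{equation}
where $A=\max\{0,\,2.856+0.172N'-0.853N\}$.

If $N'\le7$, then $N\ge3$ and $A\le\max\{0,\,4.06-0.853N\}$. The right side of (\ref{eq:C}) is then less than $37$, while the left side exceeds $39$. If $N'\ge8$, then $A\le\max\{0,\,0.53N'-0.853N\}$. Maximizing over $N$ gives $4.22NA+1.04A^2\le0.45N'^2$. So $0.343N'^2\le15.4$, which is false.

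This completes the proof of Proposition~\ref{prop:I}.\qed

\end{document}
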